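\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\Arf}{\operatorname{Arf}}

\begin{document}

\title[Milnor invariants and self $C_k$-concordance]{Milnor invariants, self $C_k$-concordance and the higher-order Arf invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor invariants in which no index occurs more than $k$ times are known to be preserved by self $C_k$-moves. We complete this to a classification of string links up to self $C_k$-concordance, for all $k$ and any number of components. For even $k\geq 4$, these invariants and the Arf invariants of the components are complete. For odd $k\geq 3$, an explicit number of mod~$2$ invariants must be added. The main step is to show that a boundary link whose components have Arf invariant zero bounds Whitney towers of every order in the $4$-ball. It follows that the higher-order Arf invariants of Conant, Schneiderman and Teichner vanish, contrary to their conjecture.
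\end{abstract}

\maketitle

\section{Introduction}

Milnor introduced his higher order linking numbers in 1954 to study link homotopy \cite{M1}, and he soon extended them to multi-indices with repetitions \cite{M2}. Write $r(I)$ for the largest multiplicity of an index in $I$. A \emph{self $C_k$-move} \cite{SY} is surgery on a simple tree clasper \cite{Ha} with $k+1$ leaves, all on one component. Fleming and Yasuhara \cite{FY} proved that a Milnor invariant $\mu(I)$ which is not identically zero is preserved by self $C_k$-moves exactly when $r(I)\leq k$.

They also found a boundary link which cannot be undone by self $C_3$-moves, so their theorem has no converse for these moves alone. Milnor invariants are, however, also concordance invariants. Let \emph{self $C_k$-concordance} be the equivalence relation generated by self $C_k$-moves and concordance. Do the invariants with $r(I)\leq k$ determine a string link up to this relation?

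They do for $k=1$, by Habegger and Lin \cite{HL1}, and for $k=2$, by Yasuhara \cite{Y}. For $k\geq 3$ the Arf invariants of the components are further obstructions. We settle all the remaining cases.

\medskip

\textbf{Theorem \ref{main}.} \emph{Let $k\geq 3$, and let $\sigma$ and $\sigma'$ be $m$-component string links. Consider the condition}
\begin{itemize}
\item[$(*)$] \emph{$\mu_\sigma(I)=\mu_{\sigma'}(I)$ whenever $r(I)\leq k$, and corresponding components of $\sigma$ and $\sigma'$ have the same Arf invariant.}
\end{itemize}
\emph{For even $k$, the string links are self $C_k$-concordant if and only if $(*)$ holds. For odd $k$, they are self $C_k$-concordant if and only if $(*)$ holds and $\beta(\sigma^{-1}\sigma')=0$. Here $\beta$ is computed from the Milnor invariants with $r(I)=k+1$, and it takes every value in $\Z_2^{\nu(m,k)}$.}

\medskip

The number $\nu(m,k)$ is given by \eqref{nu}, and it is positive for $m\geq 2$. Corollary \ref{links} gives the corresponding criterion for a link to be self $C_k$-concordant to the unlink.

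Meilhan and Yasuhara \cite{MY} classified $2$-component string links up to self $C_3$-concordance. Audoux, Meilhan and Yasuhara \cite{AMY} characterized the invariants with $r(I)\leq k$ by moves on welded string links. The closest general result for classical links is due to Conant, Schneiderman and Teichner \cite{CST3}. They showed that a link is trivial up to a twisted version of self $C_k$-concordance if and only if its $k$-repeating Milnor invariants and $k$-repeating higher-order Arf invariants vanish.

The higher-order Arf invariants $\Arf_j$, $j\geq 2$, are obstructions to raising the order of a Whitney tower, and their range was left undetermined. They were conjectured to be nontrivial \cite[Conjecture 1.17]{CST1}; see \cite{Cha2} for the place of this problem in the theory. We remove them by means of the following theorem.

\medskip

\textbf{Theorem \ref{boundary}.} \emph{A boundary link whose components have Arf invariant zero bounds a Whitney tower of order $n$ in $B^4$ for every $n$.}

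\medskip

For knots this is due to Schneiderman \cite{Sch}. For links it implies that $\Arf_j=0$ for all $j\geq 2$ (Corollary \ref{arf}), so the conjecture is false. For instance, the Bing double of the figure-eight knot bounds Whitney towers of every order, although it is not slice.

\section{Classification up to self $C_k$-concordance}

Links are ordered, oriented and zero-framed. We work in the smooth category unless we say otherwise. Fix $k\geq 3$.

Let $\sL$ be the free Lie ring on $X_1,\dots,X_m$. For a multidegree $e\in\Z^m$, let $\sL(e)$ be the corresponding homogeneous part, and let $w(e)$ be its rank, which is given by Witt's formula. Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $\Z^m$. When $k=2l-1$, call $e$ \emph{$j$-critical} if $e_j=l$ and $0\leq e_i<l$ for all $i\neq j$, and put
\begin{equation}\label{nu}
\nu_j=\sum_{e\ j\text{-critical}}\Big(w(e)-\sum_{i\neq j}w(e-\epsilon_i)\Big),\qquad \nu(m,k)=\nu_1+\dots+\nu_m .
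\end{equation}

\begin{theorem}\label{main}
Let $k\geq 3$, and let $\sigma$ and $\sigma'$ be $m$-component string links. For even $k$, they are self $C_k$-concordant if and only if $(*)$ holds. For odd $k$, they are self $C_k$-concordant if and only if $(*)$ holds and $\beta(\sigma^{-1}\sigma')=0$. Here $\beta$ is computed from the Milnor invariants with $r(I)=k+1$, and it takes every value in $\Z_2^{\nu(m,k)}$.
\end{theorem}

We first restate the theorem in terms of the concordance group of string links. Let $\cN$ be the normal subgroup of classes that are self $C_k$-concordant to the trivial string link. Then $\sigma$ and $\sigma'$ are self $C_k$-concordant exactly when $\sigma^{-1}\sigma'\in\cN$. Let $\cK$ be the set of classes whose Arf invariants and Milnor invariants with $r(I)\leq k$ vanish. We have $\cN\subset\cK$, by \cite{FY} and because $C_3$-moves and concordance preserve the Arf invariant.

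Let $\bar A$ be the quotient of $\Z\langle X_1,\dots,X_m\rangle$ by the monomials in which some variable occurs more than $k$ times. Let $x_i$ and $\lambda_i$ be the bottom meridians and the longitudes of a string link. By Stallings' theorem \cite{St}, there is a unique homomorphism $E$ from the group of the string link to $1+(X_1,\dots,X_m)\subset\bar A$ with $E(x_i)=1+X_i$. The coefficient of $X_{i_1}\cdots X_{i_s}$ in $E(\lambda_j)$ is $\mu(i_1\dots i_sj)$. So the invariants with $r(I)\leq k$ record the elements $E(\lambda_j)$ modulo $(X_j)^k$. For a product,
\[
E(\lambda_j(\sigma\tau))=E(\lambda_j(\sigma))\cdot\sigma_*E(\lambda_j(\tau)),
\]
where $\sigma_*$ is the automorphism $X_i\mapsto E(\lambda_i(\sigma))^{-1}X_iE(\lambda_i(\sigma))$ of $\bar A$. It preserves each ideal $(X_j)$. Hence $\cK$ is a subgroup, and $(*)$ holds exactly when $\sigma^{-1}\sigma'\in\cK$. Our task is to compute $\cK/\cN$.

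For $\sigma\in\cK$, write $E(\lambda_j)=1+\theta_j(\sigma)$, with $\theta_j(\sigma)\in (X_j)^k$. As $(X_j)^{k+1}=0$, the automorphism $\sigma_*$ is the identity and $\theta_j\colon\cK\to\bar A$ is a homomorphism.

We will use some known facts about trees. For a finitely generated free abelian group $H$, let $\sL_n(H)$ be the degree $n$ part of the free Lie ring on $H$, and put
\[
\sD_n(H)=\ker\big([\ ,\ ]\colon H\otimes\sL_{n-1}(H)\to\sL_n(H)\big).
\]
If the Milnor invariants of length less than $n$ of a $p$-component string link vanish, those of length $n$ form an element $\mu_n\in\sD_n(\Z^p)$. This element is additive under products, and every element of $\sD_n(\Z^p)$ occurs when $n\geq3$ \cite{HL2, Orr}.

A vertex-oriented unitrivalent tree $t$ with $n$ leaves labeled by $H$ defines $\eta(t)=\sum_v h_v\otimes t_v\in\sD_n(H)$. Here $h_v$ is the label of the leaf $v$, and $t_v$ is the bracket obtained by making $v$ the root. Let $\sT_n(H)$ be the subgroup spanned by these elements. For rooted trees, $(J,J')$ denotes the bracket and $\langle J,J'\rangle$ the tree obtained by gluing the roots. Levine \cite[Section 2]{Le} proved that $\sD_n(H)=\sT_n(H)$ for odd $n$, and that there is a natural isomorphism
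\begin{equation}\label{levine}
\sD_{2l}(H)/\sT_{2l}(H)\cong\Z_2\otimes\sL_l(H),\qquad \tfrac12\eta\langle J,J\rangle\mapsto J .
\end{equation}

Our conventions on Whitney towers are those of \cite{CST1}. Each Whitney disk has a rooted tree $J$ and each unpaired intersection has an unrooted tree, with leaves labeled by link components. A Whitney disk which is not framed contributes a \emph{twisted tree} $J^\infty$. A tower has \emph{order $n$} if its Whitney disks are framed and its unpaired intersections have trees with at least $n+2$ leaves. In a \emph{twisted} tower of order $n$, Whitney disks whose trees have at least $n/2+1$ labeled leaves need not be framed. We use the following three facts.

\begin{itemize}
\item[(W1)] A link bounds a Whitney tower in $B^4$ with a given collection of trees and twisted trees if and only if it is obtained from the unlink by concordances and by surgeries on simple tree claspers and twisted claspers with that collection of trees \cite[Theorem 1]{CST3}. In particular, every tree or twisted tree is the only tree of some tower.
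\item[(W2)] Suppose the only tree of such a tower is $t$, with $n$ leaves, or $J^\infty$, with $n/2$ labeled leaves and twisting $\pm1$. Then the Milnor invariants of length less than $n$ vanish, and $\mu_n$ is $\pm\eta(t)$ or $\pm\frac12\eta\langle J,J\rangle$, respectively \cite{CST2}.
\item[(W3)] A boundary twist on a Whitney disk with tree $(J,J')$ changes its twisting by $\pm 1$ and creates one intersection, with tree $\langle (J,J'),J'\rangle$ \cite{CST1}.
\end{itemize}

The next lemma is \cite[Proposition 3.1]{FY}. It is stated there with $P$ a single component of a link, but the proof is local and removes one chosen leaf at a time, so it gives the following.

\begin{lemma}\label{delete}
Let $P$ be a union of components of a tangle, and let $C$ be a simple tree clasper with at least $s+1\geq2$ leaves on $P$. Then surgery on $C$ is realized by isotopies and by surgeries on simple tree claspers with $s+1$ leaves, all on $P$.
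\end{lemma}

Call a multidegree \emph{heavy} if one of its entries exceeds $k$. Call a tree heavy if some label occurs on it more than $k$ times.

\begin{lemma}\label{closure}
A string link $\sigma$ lies in $\cN$ if and only if its closure is self $C_k$-concordant to the unlink. This holds if the closure bounds a framed Whitney tower whose trees are all heavy.
\end{lemma}

\begin{proof}
The second sentence follows from (W1) and Lemma \ref{delete}. In the first, only the `if' part needs proof; compare \cite{HL2}. The string link $\sigma$ is obtained from its closure $L$ by removing a ball, which is a regular neighborhood of a star $Y$ joining a base point to each component. By general position, any self $C_k$-move can be performed away from this ball.

Given a concordance from $L$ to $L'$, extend $Y$ to a generic map $Y\times[0,1]\to S^3\times[0,1]$. We take $Y\times 1$ to lie in the top boundary, the center of $Y$ to trace an arc missing the annuli, and the ends of $Y$ to trace spanning arcs of the annuli. Push all double points, and all other intersections with the annuli, off the edge $Y\times1$. This changes $L'$ only by an isotopy. Removing a regular neighborhood of the embedded $Y\times[0,1]$ leaves $B^3\times[0,1]$, and in it a concordance from $\sigma$ to a string link with closure $L'$.

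Thus $\sigma$ is self $C_k$-concordant to a string link whose closure is the unlink. A string link with slice closure is concordant to the trivial one.
\end{proof}

\begin{lemma}\label{inj}
Fix $j$. For $i\neq j$, let $z_i$ be a noncommutative polynomial over $\Z$ or $\Z_2$, all of whose monomials contain $X_j$. If $\sum_{i\neq j}[X_i,z_i]=0$, then every $z_i$ is zero.
\end{lemma}

\begin{proof}
Otherwise, let $s$ be the largest number of letters preceding the first $X_j$ in a monomial of some $z_i$. In the sum, monomials with $s+1$ letters before the first $X_j$ come only from the terms $X_iz_i$, and they cannot cancel.
\end{proof}

We can now bound $\cK/\cN$ from above. The proof uses Corollary \ref{arf}, which does not depend on the rest of this section.

\begin{prop}\label{upper}
The group $\cK/\cN$ is trivial if $k$ is even, and has order at most $2^{\nu(m,k)}$ if $k$ is odd.
\end{prop}

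\begin{proof}
Let $\cK^n\subset\cK$ be the subgroup on which the Milnor invariants of length less than $n$ vanish, so $\cK^2=\cK$. If $\sigma\in\cK^{2mk+2}$, its closure bounds a twisted Whitney tower of order $2mk$, by Corollary \ref{arf}. After the twisted disks are framed using (W3), every tree has more than $mk$ leaves and so is heavy. Lemma \ref{closure} gives $\cK^{2mk+2}\subset\cN$.

The homomorphism $\mu_n$ on $\cK^n$ has kernel $\cK^{n+1}$, so
\[
[\cK^n\cN:\cK^{n+1}\cN]=[\mu_n(\cK^n):\mu_n(\cK^n\cap\cN)].
\]
Moreover $\mu_n(\cK^n)$ lies in the sum of the homogeneous parts $\sD(d)$ of $\sD_n(\Z^m)$ with $d$ heavy. Fix such a $d$. By (W1), (W2) and Lemma \ref{closure}, the group $\mu_n(\cK^n\cap\cN)$ contains $\eta(t)$ for every tree $t$ of multidegree $d$. By Levine's theorem these span $\sD(d)$, unless $d=2e$ with $e$ integral.

Suppose $d=2e$, and let $J=(i,J')$ have multidegree $e$. Take a link bounding a tower whose only tree is $J^\infty$, with twisting $\pm1$. By (W3), it also bounds a framed tower whose only tree has multidegree $d-\epsilon_i$. If $d-\epsilon_i$ is heavy, it follows that $\frac12\eta\langle J,J\rangle\in\mu_n(\cK^n\cap\cN)$. By \eqref{levine}, the quotient of $\sD(d)$ by all the elements found so far is
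\[
\Z_2\otimes\Big(\sL(e)\Big/\sum_{i\,:\ d-\epsilon_i\text{ heavy}}[X_i,\sL(e-\epsilon_i)]\Big).
\]
If $d-\epsilon_i$ is heavy for all $i$, this group is zero. That is so unless exactly one entry $d_j$ exceeds $k$ and $d_j=k+1$, which means that $k$ is odd and $e$ is $j$-critical. In that case the sum runs over $i\neq j$. Since $\Z_2\otimes\sL$ embeds in the free associative $\Z_2$-algebra, Lemma \ref{inj} shows that the quotient has dimension $w(e)-\sum_{i\neq j}w(e-\epsilon_i)$. Multiplying the indices over all $n$ gives the bound.
\end{proof}

Now let $k=2l-1$. To construct $\beta$, fix $j$. Let $\pi$ be the free group on the $x_i$ with $i\neq j$, and let $M\subset\bar A$ be the subring generated by the $X_i=x_i-1$ with $i\neq j$. It is the quotient of $\Z\pi$ by the $(k+1)$st powers of the ideals $(x_i-1)$, so it inherits the involution $\bar g=g^{-1}$. Conjugation by $\pi$ on $\bar A$ extends linearly to an action $u*z$ of $\Z\pi$. Since $X_i*z=[X_i,z]x_i^{-1}$, this action raises the degree in $X_i$ and descends to $M$. Define
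\[
\rho_j\colon M^{\otimes(k+1)}\to\bar A,\qquad
\rho_j(u_0\otimes\dots\otimes u_k)=\bar u_0*\big((u_1*X_j)\cdots(u_k*X_j)\big).
\]

The group $\pi$ acts on $M$ by left multiplication, and diagonally on its tensor powers and on their subgroups $\sL_n(M)$, $\sT_n(M)$ and $\sD_n(M)$. The map $\rho_j$ is invariant under this action. All these groups are graded by multidegree in the $X_i$, $i\neq j$. Let $P_j$ be the quotient of $\Z_2\otimes\sL_l(M)$ by the homogeneous parts in which some $X_i$ has degree at least $l$, and put
\[
Q_j=P_j\Big/\sum_{i\neq j}(x_i-1)P_j .
\]

\begin{lemma}\label{algebra}
The isomorphism \eqref{levine} induces an isomorphism
\[
\rho_j(\sD_{k+1}(M))/\rho_j(\sT_{k+1}(M))\cong Q_j,
\]
and $\dim Q_j\geq\nu_j$.
\end{lemma}

\begin{proof}
The map $\rho_j$ kills the parts of heavy multidegree. Let $\bar\sD$ be the quotient of $\sD_{k+1}(M)$ by these parts. The operator $x_i-1$ is the sum of the derivation $\partial_i$, which extends left multiplication by $X_i$, and of terms of higher degree.

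Let $\iota$ be the multiplicative map from tensor powers of $M$ to $\Z\langle X_1,\dots,X_m\rangle$ given on monomials by
\[
\iota(X_{i_1}\cdots X_{i_s})=[X_{i_1},[X_{i_2},\dots[X_{i_s},X_j]\dots]].
\]
We use it only in multidegrees $c$ that are not heavy. By Lazard elimination \cite[Chapter 0]{Re}, it is injective there, and it identifies the multidegree $c$ part of $\sL_n(M)$ with $\sL(c+n\epsilon_j)$. It also carries $\partial_i$ to $[X_i,\,\cdot\,]$.

We claim that the kernel of $\rho_j$ on $\bar\sD$ is $\sum_i(x_i-1)\bar\sD$. One inclusion is the invariance of $\rho_j$. For the other, let $\rho_j(\xi)=0$, and let $\xi_c$ be a homogeneous component of $\xi$ of least total degree. The identity $X_iu\otimes z=\partial_i(u\otimes z)-u\otimes\partial_iz$ lets us write
\[
\xi_c=1\otimes z+\sum_i\partial_i\zeta_i,
\]
with $z\in\sL_k(M)$ of multidegree $c$ and $\zeta_i\in M\otimes\sL_k(M)$ of multidegree $c-\epsilon_i$. By invariance, the part of $\rho_j(\xi)$ of multidegree $c+k\epsilon_j$ is $\iota(z)$. Hence $z=0$.

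Now apply the bracket map $b\colon M\otimes\sL_k(M)\to\sL_{k+1}(M)$. It kills $\xi_c$, so $\sum_i\partial_ib(\zeta_i)=0$. Applying $\iota$ and Lemma \ref{inj}, we get $b(\zeta_i)=0$, that is, $\zeta_i\in\sD_{k+1}(M)$. Subtracting $\sum_i(x_i-1)\zeta_i$ from $\xi$ removes $\xi_c$ and changes only components of higher degree. The claim follows by induction.

The isomorphism \eqref{levine} is equivariant and halves multidegrees. It therefore identifies $\bar\sD$ modulo the image of $\sT_{k+1}(M)$ with $P_j$. Together with the claim, this gives the asserted isomorphism.

Finally, $\dim P_j=\sum w(e)$, summed over the $j$-critical $e$. The operator $x_i-1$ kills the part of $P_j$ of degree $l-1$ in $X_i$, so its rank is at most $\sum w(e-\epsilon_i)$. Hence $\dim Q_j\geq\nu_j$.
\end{proof}

\begin{lemma}\label{tie}
Let $Z=D^2\times[0,1]$ be a cylinder meeting a string link $\sigma$ in $p$ vertical arcs, all oriented upward and all on the $j$th component. Replace them by a $p$-component string link $\gamma$ whose Milnor invariants of length at most $k$ vanish. Then $E(\lambda_i)$ is unchanged for $i\neq j$, and $E(\lambda_j)$ is multiplied on the left by
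\[
1+\rho_j(g_*\mu_{k+1}(\gamma)).
\]
Here $g\colon\Z^p\to M$ sends the basis to elements $g_1,\dots,g_p$ of $\pi$ that depend only on $Z$. Every $p$-tuple in $\pi$ arises from some $Z$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_p$ be the bottom meridians of the arcs in $Z$. Their images under $E$ lie in $1+(X_j)$, a nilpotent group of class at most $k$. By Stallings' theorem there is a homomorphism from $\pi_1(Z\setminus\gamma)$ to this group with the same values on the $y_v$. The longitudes of $\gamma$ lie in the $k$th term of the lower central series, so this homomorphism takes equal values on corresponding top and bottom meridians. Thus it agrees with $E$ on $\partial Z$. By van Kampen's theorem the two fit together, and by uniqueness they give the map $E$ of the new string link. In particular $E(\lambda_i)$ is unchanged for $i\neq j$.

Let $g_v^{-1}$ be the loop which follows $\lambda_j$ as far as the $v$th arc and returns by way of the base point of $Z$. Then $y_v=g_vx_jg_v^{-1}$. The new $j$th longitude is the old one multiplied on the left by the elements $g_v^{-1}\lambda_v(\gamma)g_v$. Write $\mu_{k+1}(\gamma)=\sum_v Y_v\otimes\xi_v$, where the $Y_v$ are the basis of $\Z^p$. Since $(X_j)^{k+1}=0$,
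\[
E(\lambda_v(\gamma))=1+\xi_v(g_1X_jg_1^{-1},\dots,g_pX_jg_p^{-1}).
\]
For the same reason we may set $x_j=1$ in each $g_v$, so that $g_v\in\pi$. This proves the formula. To obtain prescribed $g_v$, thicken a disk with $p$ fingers that reach the $j$th component along suitable arcs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For even $k$, Proposition \ref{upper} says that $\cK=\cN$, as required. For odd $k$, write $M_j$ for the ring $M$ attached to $j$, and consider the homomorphism
\[
\theta=(\theta_1,\dots,\theta_m)\colon\cK\to\bigoplus_j\bar A/\rho_j(\sT_{k+1}(M_j)).
\]
A self $C_k$-move is an operation as in Lemma \ref{tie}, with $p=k+1$ and $\mu_{k+1}(\gamma)=\pm\eta(t)$ for a tree $t$. Since $\theta$ is also a concordance invariant, it vanishes on $\cN$.

Choose $g_1,\dots,g_p\in\pi$ spanning $M_j$ additively. Then $g\colon\Z^p\to M_j$ is a split surjection, so $g_*$ maps $\sD_{k+1}(\Z^p)$ onto $\sD_{k+1}(M_j)$. Apply Lemma \ref{tie} to the trivial string link, and correct the Arf invariants by tying in local knots. This gives elements of $\cK$ for which $\theta_j$ is any prescribed element of $\rho_j(\sD_{k+1}(M_j))$ and the other $\theta_i$ vanish.

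By Lemma \ref{algebra}, the image of $\theta$ therefore contains a copy of $\bigoplus_jQ_j$, which has order at least $2^{\nu(m,k)}$. By Proposition \ref{upper}, the group $\cK/\cN$ has order at most $2^{\nu(m,k)}$. Hence $\theta$ induces an isomorphism
\[
\beta\colon\cK/\cN\longrightarrow\bigoplus_jQ_j\cong\Z_2^{\nu(m,k)}.
\]
The coefficients of $\theta_j$ are Milnor invariants in which $j$ occurs exactly $k+1$ times and every other index at most $k$ times. This completes the proof.
\end{proof}

\begin{example}
For two components the sum \eqref{nu} telescopes, and
\[
\nu(2,2l-1)=2\,w(l,l-1)=\frac{2}{l}\binom{2l-2}{l-1}.
\]
So there are $2$, $4$ and $10$ independent mod $2$ invariants for $k=3$, $5$ and $7$. The first of these is the case treated in \cite{MY}. For any $m\geq2$, the terms of \eqref{nu} are nonnegative, and $e=l\epsilon_1+\epsilon_2$ contributes $1$. Thus $(*)$ alone is insufficient for every odd $k\geq 3$.
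\end{example}

\section{Whitney towers for boundary links}

\begin{theorem}\label{boundary}
A boundary link whose components have Arf invariant zero bounds a Whitney tower of order $n$ in $B^4$ for every $n$.
\end{theorem}

We will slice the link in a $4$-manifold with an even intersection form, and then remove the homology of that manifold by surgery. The setting is that of Cappell and Shaneson \cite{CS}. The surgery obstruction need not vanish, but it does vanish modulo any power of the augmentation ideal. The new point is that the remaining error can be absorbed by a Whitney tower of high order.

Let $L$ be a link as in the theorem. Let $F$ be the free group on $x_1,\dots,x_m$, and let $\fI\subset\Z F$ be the augmentation ideal. We write $s\cdot s'$ for the equivariant intersection number of two spheres; it is linear in $s$ and conjugate linear in $s'$. For a matrix $R$, let $R^*$ be the conjugate transpose. Put
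\[
\Omega_0=\begin{pmatrix}0&1_h\\0&0\end{pmatrix},\qquad \Omega=\Omega_0+\Omega_0^*,
\]
so that $\Omega$ is the hyperbolic matrix of size $2h$ and $\Omega^2=1$.

\begin{lemma}\label{manifold}
The link $L$ bounds disjoint embedded disks $\Delta$ in a compact simply connected $4$-manifold $V$ with $\partial V=S^3$ and $H_2(V)\cong\Z^{2h}$, such that:
\begin{enumerate}
\item $\pi_1(V\setminus\Delta)=F$, and $x_i$ is a meridian of the $i$th disk;
\item for each $N\geq1$ there are $s_1,\dots,s_{2h}\in\pi_2(V\setminus\Delta)$ with intersection matrix $\Omega+R+R^*$, where the entries of $R$ lie in $\fI^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_L$ be the zero surgery on $L$, with a spin structure extending that of the link exterior. Disjoint Seifert surfaces give a map $M_L\to\bigvee^m S^1$ which takes suitable meridians to the $x_i$. Its class in
\[
\Omega_3^{\rm spin}\big(\textstyle\bigvee^mS^1\big)\cong(\Omega_2^{\rm spin})^m\cong\Z_2^m
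\]
is given by the capped off Seifert surfaces, that is, by the Arf invariants of the components. So $M_L$ bounds a spin $4$-manifold $W$ over which the map extends. After surgery on circles we may assume that $\pi_1W=F$.

Attach $2$-handles to $W$ along the meridians so as to undo the surgery. This gives a simply connected manifold $V$ with boundary $S^3$. The cocores $\Delta$ are bounded by $L$, and $V\setminus\Delta\simeq W$. The attaching circles are a basis of $H_1(W)$, so $H_2(W)\cong H_2(V)$. The intersection form on this group is thus even and unimodular. By Rokhlin's theorem we can make its signature zero by connected sums with suitably oriented K3 surfaces, and then it is hyperbolic.

Since $H_2(F)=0$, a hyperbolic basis is represented by spheres $s_a$ in $W$. Their normal Euler numbers are even, so each $s_a\cdot s_a$ has the form $u+\bar u$ with $u\in\Z F$. Hence their intersection matrix is $U+U^*$ with $U$ upper triangular, and the augmentation of $U$ must be $\Omega_0$. Taking $R=U-\Omega_0$ proves (2) for $N=1$.

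We continue by Hensel's lemma for quadratic forms; compare Wall \cite{Wa}. Suppose the entries of $R$ lie in $\fI^N$. Replace the $s_a$ by the linear combinations given by the rows of $P=1-R\Omega$. Since $P\Omega P^*=\Omega-R-R^*+R\Omega R^*$, the new intersection matrix is
\[
P(\Omega+R+R^*)P^*=\Omega+R'+R'^*,\qquad R'=PRP^*-R+R\Omega_0R^*.
\]
The entries of $R'$ lie in $\fI^{2N}$. The matrix $P$ need not be invertible, and we will not need it to be.
\end{proof}

The next lemma is the local model that absorbs the error $R$.

\begin{lemma}\label{model}
Let $T$ be a trivial tangle of $N\geq3$ arcs in a $3$-ball $Z$, with standard meridians $y_1,\dots,y_N$. In $Z\times[0,2]$ there are a Whitney tower $\cW$ of order $N-2$ on $N$ disks, and two embedded spheres $S$ and $S'$ disjoint from $\cW$, such that:
\begin{enumerate}
\item $\cW$ coincides with $T\times[0,2]$ in $Z\times[0,1]$ and near the boundary of $Z\times[0,2]$;
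\item $S$ and $S'$ meet $Z\times[0,1]$ in disks, and all points of $S\cap S'$ lie in these disks;
\item for suitable orientations and basings, the intersection number of these two disks over $\Z[\pi_1(Z\setminus T)]$ is $(y_1-1)\cdots(y_N-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_0$ and $b$ be circles bounding small disjoint disks in $Z\setminus T$. Let $D_b$ be the disk bounded by $b$, and let $z$ be a meridian of $b$. Take a simple tree clasper $C$ whose $N$ trivalent vertices lie on a path from a leaf on $a_0$ to a leaf on $b$, with the $t$th vertex carrying a leaf on the $t$th arc of $T$.

Surgery on $C$ can be regarded as changing only $a_0$. It replaces $a_0$ by its band sum $a$ with a curve representing the iterated commutator of the other leaves \cite{Ha}. Rerouting an edge of $C$ conjugates the corresponding entry of the commutator by an arbitrary element, and adding a half twist inverts that entry. So we can arrange that $a$ represents
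\[
[y_1,[y_2,\dots[y_N,z]\dots]],\qquad [u,v]=uvu^{-1}v^{-1},
\]
in the free group $\pi_1(Z\setminus(T\cup b))=\langle y_1,\dots,y_N,z\rangle$. If $b$ is erased, then $C$ has a trivial leaf and the surgery does nothing. Hence $a$ bounds an embedded disk $D_a$ in $Z\setminus T$.

In $Z\times[0,1]$, take the disks
\[
\big(D_a\times\tfrac13\big)\cup\big(a\times[\tfrac13,1]\big)\quad\text{and}\quad \big(D_b\times\tfrac23\big)\cup\big(b\times[\tfrac23,1]\big).
\]
They meet in $(a\cap D_b)\times\frac23$. Their intersection number is therefore the Fox derivative of the above word with respect to $z$, evaluated at $z=1$. If a word $v$ becomes trivial at $z=1$, the derivative of $[y,v]$ there is $y-1$ times that of $v$. This gives (3).

In $Z\times[1,2]$ we undo the surgery in a different way. By Lemma \ref{delete} with $P=T$, the tangle $T\cup a\cup b$ is changed into $T\cup a_0\cup b$ by isotopies and by surgeries on simple tree claspers with $N$ leaves, all on $T$. Each of these surgeries takes place in a ball $Z'$ that misses the two circles. On the boundary of the $4$-ball $Z'\times[t,t']$, the tangles before and after the surgery form a link obtained from the unlink by surgery on one tree with $N$ leaves. By (W1), it bounds a Whitney tower of order $N-2$ in this $4$-ball. Together with the tracks of the isotopies, these towers form $\cW$.

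Throughout this process the two circles move by isotopy, and they sweep out disjoint embedded annuli missing $\cW$. Cap the annuli with the disjoint disks bounded by $a_0$ and $b$ to complete $S$ and $S'$.
\end{proof}

The last lemma improves the fundamental group. The use of finger moves for this purpose goes back to Casson \cite{Ca}; see also \cite{FT}.

\begin{lemma}\label{nilpotent}
Let $\cW$ be a Whitney tower of order $n$ in a compact simply connected $4$-manifold $V$. By finger moves and the addition of their Whitney disks, $\cW$ can be changed into a tower of order $n$ whose complement has nilpotent fundamental group. The changes can be made away from any given finite set of immersed spheres in $V\setminus\cW$.
\end{lemma}

\begin{proof}
The group $G=\pi_1(V\setminus\cW)$ is finitely generated and $V$ is simply connected. So $G$ is generated by finitely many based meridians $z_1,\dots,z_p$ of disks of $\cW$. It suffices to kill the finitely many commutators $[\dots[[z_{i_1},z_{i_2}],z_{i_3}],\dots,z_{i_{n+2}}]$.

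Two based meridians $z$ and $z'$ determine an arc with its ends on the tower, which we may take to miss the given spheres. Perform a finger move along this arc. The new exterior is obtained from the exterior of the old tower and the arc by attaching a $2$-handle along $[z,z']$, and the cocore of this handle is the Whitney disk of the finger move \cite{Ca, FQ}. If we leave the two new intersections unpaired, the group is divided by $[z,z']$. If we add the Whitney disk to the tower, the group is unchanged and $[z,z']$ is a meridian of the new disk.

Use the second option $n$ times, to obtain a Whitney disk of order at least $n$ with meridian $[\dots[z_{i_1},z_{i_2}],\dots,z_{i_{n+1}}]$. Then use the first option on this meridian and $z_{i_{n+2}}$. This kills the commutator, and the only new unpaired intersections have order at least $n$. Repeat for each commutator.
\end{proof}

We need two results from topological $4$-manifold theory.

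\begin{itemize}
\item[(F1)] Let $X$ be an oriented $4$-manifold whose fundamental group is good, for instance nilpotent. If $2h$ elements of $\pi_2(X)$ have equivariant intersection matrix $\Omega$, then $X$ is homeomorphic to a connected sum of a $4$-manifold with $h$ copies of $S^2\times S^2$. This is Freedman's hyperbolic embedding theorem \cite{FQ}, as stated in \cite[Section 2.1]{PRT}. The hypothesis there on reduced self-intersection numbers is automatic, since in an oriented manifold they are determined by the intersection form.
\item[(F2)] A link that bounds a locally flat Whitney tower of order $n$ in $B^4$ also bounds a smooth one \cite[Remark 2.1]{CST1}. Indeed, by Quinn's handle straightening theorem \cite[Section 8.1]{FQ}, each disk can be smoothed after finger moves. The Whitney disks of these moves are smoothed in turn, until the new unpaired intersections have order at least $n$.
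\end{itemize}

\begin{proof}[Proof of Theorem \ref{boundary}]
Fix $n\geq1$ and put $N=n+2$. Take $V$, $\Delta$, $s_a$ and $R$ from Lemma \ref{manifold}, and represent the $s_a$ by immersed spheres. As a left ideal, $\fI$ is generated by the elements $x_i-1$. So each entry $R_{ab}$ is a finite sum of terms
\[
u=\pm g(x_{i_1}-1)\cdots(x_{i_N}-1),\qquad g\in F.
\]

For each such term, choose a $4$-ball $Z\times[0,2]$ in $V$ that meets $\Delta$ in $T\times[0,2]$, in such a way that $y_t$ maps to $x_{i_t}$. A regular neighborhood of a star with $N$ suitable arcs ending on $\Delta$ will do. By general position these balls can be chosen disjoint from each other and from the spheres $s_a$. In each ball, replace $T\times[0,2]$ by the tower of Lemma \ref{model}. We obtain a Whitney tower $\cW\subset V$ of order $n$ bounded by $L$, together with spheres $S_u$ and $S'_u$ in its complement.

Let $X_0$ be the complement in $V$ of $\Delta$ and the half balls $Z\times[1,2]$. Removing a neighborhood of a star does not affect the fundamental group, so $\pi_1X_0=F$. Also $X_0\subset V\setminus\cW$. All the intersection points among our spheres, and the loops that define their group elements, lie in $X_0$. Thus the intersection numbers in $V\setminus\cW$ are the images of numbers computed in $\Z F$.

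After changing the basing and orientation of $S_u$, we have $S_u\cdot S'_u=u$. We also have $S_u\cdot S_u=S'_u\cdot S'_u=0$, since these spheres are embedded and lie in a ball. They are disjoint from the $s_a$ and from the spheres in the other balls. For every term $u$ of every entry $R_{ab}$, subtract $S_u$ from $s_a$ and add $S'_u$ to $s_b$. This changes the intersection matrix by $-R-R^*$. So we have $2h$ elements of $\pi_2(V\setminus\cW)$ with intersection matrix exactly $\Omega$.

By Lemma \ref{nilpotent} we may assume that $\pi_1(V\setminus\cW)$ is nilpotent. This only passes to a quotient group, so the matrix is still $\Omega$. By (F1), applied to $V\setminus\cW$, there is a homeomorphism
\[
V\approx V'\,\#\,h(S^2\times S^2)
\]
with $\cW$ contained in $V'$. The manifold $V'$ is simply connected with boundary $S^3$, and $H_2(V')=0$ because $H_2(V)\cong\Z^{2h}$. By Freedman's theorem \cite{FQ}, it is homeomorphic to $B^4$, and by coning we may take the homeomorphism to be the identity on the boundary. So $L$ bounds a locally flat Whitney tower of order $n$ in $B^4$, and (F2) finishes the proof.
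\end{proof}

\begin{cor}\label{arf}
The higher-order Arf invariants $\Arf_j$ vanish for all $j\geq2$. For $n\geq3$, a link bounds a twisted Whitney tower of order $n$ in $B^4$ if and only if its Milnor invariants of length at most $n+1$ and the Arf invariants of its components vanish.
\end{cor}

\begin{proof}
We recall the classification in \cite{CST1, CST2}. Links bounding twisted towers of order $a$ represent the elements of an abelian group $\mathsf W^\infty_a$, and a link represents zero exactly when it bounds a twisted tower of order $a+1$. Such links have vanishing Milnor invariants of length at most $a+1$. The invariants of length $a+2$ define a homomorphism on $\mathsf W^\infty_a$, which is injective unless $a=4j-2$. For $a=2$, its kernel is detected by the Arf invariants of the components, and these vanish for any link bounding a twisted tower of order $3$. For $a=4j-2$, the kernel is by definition the domain of $\Arf_j$. It is generated by boundary links, namely internal band sums of iterated Bing doubles of a knot \cite{CST2}.

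If $j\geq2$, these boundary links bound twisted towers of order at least $6$, so their components have Arf invariant zero. By Theorem \ref{boundary} they represent zero in $\mathsf W^\infty_{4j-2}$. Hence the kernel is trivial. The second assertion follows by induction on the order.
\end{proof}

\section{Further results}

Theorem \ref{main} also decides when a closed link is trivial.

\begin{cor}\label{links}
Let $k\geq3$, and let $L$ be the closure of a string link $\sigma$. Then $L$ is self $C_k$-concordant to the unlink if and only if $\bar\mu_L(I)=0$ whenever $r(I)\leq k$, the components of $L$ have Arf invariant zero, and, if $k$ is odd, $\beta(\sigma)=0$.
\end{cor}

\begin{proof}
The invariant $\bar\mu_L(I)$ is $\mu_\sigma(I)$ modulo the numbers $\mu_\sigma(I')$, where $I'$ is obtained from $I$ by deleting indices and permuting cyclically. As $r(I')\leq r(I)$, induction on the length shows that the first two conditions are equivalent to $\sigma\in\cK$. Now apply Lemma \ref{closure} and Theorem \ref{main}.
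\end{proof}

Habegger and Masbaum \cite{HM} showed that Milnor invariants account for all rational finite type concordance invariants of string links. For knots, Ng \cite{Ng} showed that the Arf invariant is the only finite type concordance invariant. The two statements have a common extension.

\begin{cor}
Every finite type concordance invariant of string links, with values in any abelian group, is determined by the Milnor invariants and the Arf invariants of the components.
\end{cor}

\begin{proof}
Choose an even $k\geq4$ greater than the degree of the invariant. The invariant is preserved by $C_k$-moves \cite{Ha} and by concordance, so Theorem \ref{main} applies.
\end{proof}

\begin{example}
The Bing double of any knot is a boundary link with unknotted components. It therefore bounds Whitney towers of every order, and it is self $C_k$-concordant to the unlink for every $k$. For the figure-eight knot, this link was the basic candidate for a nonzero value of $\Arf_2$, and Cha \cite{Cha1} proved that it is not slice.

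The same conclusions hold for the link obtained from the Hopf link by Whitehead doubling both components. Fleming and Yasuhara \cite{FY} showed that this link is not self $C_3$-equivalent to the unlink. So concordance cannot be omitted from Theorem \ref{main} or Corollary \ref{links}.
\end{example}

Our methods do not classify links up to self $C_k$-moves alone, where the last example shows that other finite type invariants are needed. Nor do they give an explicit tower, since the proof of Theorem \ref{boundary} passes through topological surgery. We do not know an explicit sequence of concordances and self $C_4$-moves that undoes the Bing double of the figure-eight knot.

\end{document}
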